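\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\nuG}{\nu_{\mathcal G}}
\newcommand{\omG}{\omega_{\mathcal G}}
\newcommand{\dd}{\mathrm d}
\newcommand{\psl}{\mathrm{PSL}(2,\R)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Spectral gap and Deroin-Tholozan representations]{Spectral gap and equidistribution for the mapping class group action on Deroin-Tholozan representations}
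\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the mapping class group action on the Deroin-Tholozan components of a sphere with at least four punctures. We show that it has a spectral gap. We also show that, for a dense set of finitely supported random walks, the Goldman measure is the only atom-free stationary measure and every infinite orbit equidistributes.
\end{abstract}

\maketitle

\section{Introduction}

Some relative character varieties of representations of a punctured sphere into $\psl$ have a compact component, found by Deroin and Tholozan. The mapping class group acts ergodically on this component \cite{Mar22}, and its orbit closures and invariant measures are now known \cite{BFM25,BM26}. These results do not say how fast the action mixes, nor how a given orbit is distributed. We address both questions by means of random walks on the mapping class group.

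\subsection{The results}

Let $\Sigma_n$ be a sphere with $n\geq4$ punctures, and let $c_1,\ldots,c_n$ be standard peripheral generators of $\pi_1(\Sigma_n)$, with $c_1\cdots c_n=1$. Fix $\alpha\in(0,2\pi)^n$ with $\sum\alpha_i>2\pi(n-1)$. We write $\X$ for the Deroin-Tholozan component of the variety of representations that send each $c_i$ to a rotation of angle $\alpha_i$. It carries the Goldman probability measure $\nuG$, which is preserved by the pure mapping class group $\Gamma$ of $\Sigma_n$.

A \emph{curve} is an oriented, essential, non-peripheral simple closed curve $a$, and $\tau_a\in\Gamma$ is its Dehn twist. Let $\mathcal A_0$ be the finite set of curves represented by $c_ic_j$ with $i<j$, or by $c_ic_jc_k$ with $i<j<k$. Our first result is a quantitative form of ergodicity.

\begin{thmx}\label{thm:gap}
Let $H$ be a subgroup of $\Gamma$ that contains a non-trivial power of $\tau_a$ for every $a\in\mathcal A_0$, for instance $\Gamma$ or any subgroup of finite index. The action of $H$ on $(\X,\nuG)$ has a spectral gap: there are a finite set $S\subset H$ and $\varepsilon>0$ such that
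\[
\max_{g\in S}\|f\circ g-f\|_{2}\geq\varepsilon\|f\|_{2}
\]
for every $f\in L^2(\X,\nuG)$ of zero mean.
\end{thmx}

It follows that every lazy random walk generating $\Gamma$ mixes exponentially fast (Corollary \ref{cor:mixing}). Our second result concerns all starting points rather than almost all.

\begin{thmx}\label{thm:stationary}
Let $\mu_1$ be any finitely supported probability measure on $\Gamma$ and let $p\in(0,1]$. There is a symmetric, finitely supported probability measure $\mu_*$, whose support generates $\Gamma$, such that $\mu=(1-p)\mu_1+p\mu_*$ has the following properties.
\begin{enumerate}
\item Every $\mu$-stationary probability measure on $\X$ is a convex combination of $\nuG$ and of uniform measures on finite $\Gamma$-orbits.
\item If $x\in\X$ has an infinite orbit and $f\colon\X\to\R$ is continuous, then
\[
\lim_{k\to\infty}\sum_{g\in\Gamma}\mu^{*k}(g)f(gx)=\int f\,\dd\nuG .
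\]
The convergence is uniform on compact sets that meet no finite orbit.
\end{enumerate}
\end{thmx}

The measures $\mu$ satisfying (1) and (2) are thus dense, in total variation, among all probability measures on $\Gamma$. For $n\geq7$ there are no finite orbits \cite{BrM24}. In that case $\nuG$ is the only stationary measure, and the convergence is uniform on $\X$.

An invariant measure is stationary for every $\mu$, so Theorem \ref{thm:stationary} contains the classification of invariant measures of Bouilly-Maret \cite{BM26}. They record the classification of stationary measures as open for $n\geq5$. We solve that problem for a dense set of walks. We do not solve it for all walks, and we obtain no rate in (2).

The proofs go as follows.
\begin{enumerate}
\item Large random powers of Dehn twists expand every tangent vector on average. This gives a spectral gap on a Sobolev space of negative index, and then Theorem \ref{thm:gap}.
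\item For the same reason, an atom-free stationary measure has positive dimension.
\item Twisting along many curves in general position raises the dimension of a measure, unless it is already almost full.
\item A stationary measure of almost full dimension lies, up to a small mass, in the Sobolev space of the first step. It must then be $\nuG$.
\end{enumerate}

\subsection{A brief note on random walks}

A probability measure $\mu$ on $\Gamma$ acts on measures on $\X$ by $\mu*\nu=\sum_g\mu(g)g_*\nu$. The measure $\nu$ is \emph{stationary} if $\mu*\nu=\nu$. We call $\mu$ \emph{lazy} if $\mu(1)>0$, and \emph{admissible} if it is lazy, finitely supported, and its support generates $\Gamma$.

Two standard facts about an admissible $\mu$ will be used. First, $\mu^{*(k+1)}-\mu^{*k}$ tends to zero in total variation, by laziness. Hence any weak limit of $\mu^{*k_j}*\delta_{x_j}$ with $k_j\to\infty$ is stationary. Second, the atoms of maximal mass of a stationary measure form a finite invariant set. Removing these sets one after the other, we write a stationary measure as the sum of an atom-free stationary measure and of countably many multiples of uniform measures on finite orbits.

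\subsection{Historical remarks}

Maret \cite{Mar22} proved that $\Gamma$ acts ergodically on $\X$, adapting the method of Goldman-Xia \cite{GX11}. Bouilly-Faraco-Maret \cite{BFM25} showed that infinite orbits are dense, and we use their theorem in the proof of Theorem \ref{thm:stationary}. Bronstein-Maret \cite{BrM24} completed the list of finite orbits. Bouilly-Maret \cite{BM26} classified invariant measures, independently of \cite{BFM25}. For $n=4$, Cantat-Dupont-Martin-Baillon \cite{CDM24} classified the stationary measures of the walks driven by the three Vieta involutions. We know of no earlier classification of stationary measures for $n\geq5$, and of no earlier proof of a spectral gap on $\X$.

Several of our tools come from the theory of random diffeomorphisms. Cantat-Dujardin \cite{CD25} used twist-like parabolic automorphisms to obtain expansion on average on projective surfaces. DeWitt-Dolgopyat \cite{DD25} showed that expansion of covectors gives an essential spectral gap on Sobolev spaces, see also \cite{DDZ26}. Section \ref{sec:smoothing} follows their method. The drift functions of Subsection \ref{sec:expanding} are those of Eskin-Margulis and Benoist-Quint \cite{EM04,BQ13}.

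The scheme of steps (2) to (4) is that of Bourgain-Furman-Lindenstrauss-Mozes \cite{BFLM11} and B\'enard-He \cite{BH24}. The idea of measuring anisotropic boxes by combining submodularity with a projection theorem is taken from \cite{BH24}. Under suitable conditions on the driving measure, stationary measures of random diffeomorphisms in higher dimension have been classified by Brown-Eskin-Filip-Rodriguez Hertz \cite{BEFR25} and by B\'enard-Zhang \cite{BZ26}. The latter also prove equidistribution, and theirs is the general result closest to Theorem \ref{thm:stationary}. We neither verify nor use the hypotheses of these two papers. The derivative of a Dehn twist is essentially a transvection, and this allows a direct one-step estimate in which the only projection theorem needed is Kaufman's counting argument \cite{Kau68}.

\subsection{Organization of the paper}

Section \ref{sec:prelim} recalls what we need about $\X$ and constructs expanding random walks. In Section \ref{sec:skeleton} we state three technical lemmata and deduce both theorems from them. The lemmata are proved in Sections \ref{sec:smoothing}, \ref{sec:generic} and \ref{sec:key}.

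\section{Preliminaries}\label{sec:prelim}

\subsection{Deroin-Tholozan representations}

The space $\X$ is a compact connected real-analytic manifold of dimension $d=2(n-3)$, see \cite{DT19}. The Goldman symplectic form $\omG$ is analytic, and $\Gamma$ acts by analytic symplectomorphisms. We fix a Riemannian metric compatible with $\omG$. Its volume is proportional to $\nuG$, and $v\mapsto\omG(v,\cdot)$ is an isometry from $T\X$ to $T^*\X$.

If $[\phi]\in\X$ and $a$ is a curve, then $\phi(a)$ is elliptic. Its rotation angle defines an analytic function $\vartheta_a\colon\X\to(0,2\pi)$. We denote the Hamiltonian vector field of $\vartheta_a$ by $X_a$ and its flow by $\Phi_a^t$. For $g\in\Gamma$ we have $\vartheta_{ga}=\vartheta_a\circ g^{-1}$, $X_{ga}=g_*X_a$ and $\tau_{ga}=g\tau_ag^{-1}$. For $1\leq i\leq n-3$, set
\[
b_i=(c_1\cdots c_{i+1})^{-1},\qquad b_i'=(c_{i+1}c_{i+2})^{-1}.
\]
We rely on the following known results.

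\begin{thm}\label{thm:known}\leavevmode
\begin{enumerate}
\item \textup{(\cite[Prop.~3.3]{DT19}, \cite[\S2]{Mar22})} The flow $\Phi_a$ is $\pi$-periodic, and $\tau_a(x)=\Phi_a^{\vartheta_a(x)/2}(x)$ for all $x\in\X$.
\item \textup{(\cite{Gol86})} If $a$ and $b$ are disjoint, then the Poisson bracket $\{\vartheta_a,\vartheta_b\}$ is zero.
\item \textup{(\cite[Key Lemma]{Mar22})} The bracket $\{\vartheta_{b_i},\vartheta_{b_i'}\}$ is not identically zero.
\item \textup{(\cite[Thm.~A]{BFM25})} Every infinite $\Gamma$-orbit is dense in $\X$.
\end{enumerate}
\end{thm}

The next lemma is a form of a classical fact about trace coordinates, compare \cite{GX11}.

\begin{lem}\label{lem:span}
The differentials $\dd\vartheta_a$, $a\in\mathcal A_0$, span $T_x^*\X$ at every $x\in\X$.
\end{lem}
\begin{proof}
Let $x=[\phi]$. Lift $\phi(c_i)$ to $A_i=\cos(\alpha_i/2)I+\sin(\alpha_i/2)P_i$, where $P_i$ lies on a fixed sheet of the hyperboloid $\{\det=1\}\subset\mathfrak{sl}_2\R$. This sheet is a model of the hyperbolic plane, and $P_i$ is the fixed point of $\phi(c_i)$.

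Consider a variation $(\dot P_i)$ representing a tangent vector killed by all the $\dd\vartheta_a$. The traces of $A_iA_j$ and $A_iA_jA_k$, for $i<j<k$, have zero derivative. Expanding them, we find that $\tr(P_iP_j)$ and $\tr([P_i,P_j]P_k)=2\tr(P_iP_jP_k)$ have zero derivative. By symmetry and antisymmetry, this holds for all $i,j,k$.

Since $\sum\alpha_i\notin2\pi\Z$, there are $i,j$ with $P_i\neq P_j$. Their hyperbolic distance has zero derivative. After subtracting an infinitesimal conjugation, we may therefore assume $\dot P_i=\dot P_j=0$. Every $\dot P_k$ is then orthogonal, for the trace form, to the basis $P_i,P_j,[P_i,P_j]$. So the variation is zero.
\end{proof}

\subsection{Large powers of Dehn twists}

Theorem \ref{thm:known}(1) gives $\tau_a^N(x)=\Phi_a^{N\vartheta_a(x)/2}(x)$ for $N\in\Z$. Differentiating,
\begin{equation}\label{eq:derivative}
D\tau_a^N(v)=D\Phi_a^{t}\Big(v+\tfrac N2\,\dd\vartheta_a(v)X_a(x)\Big),\qquad v\in T_x\X,\quad t=N\vartheta_a(x)/2.
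\end{equation}
By periodicity, $D\Phi_a^t$ and its inverse are bounded independently of $t$. In particular, $\tau_a^N$ is $O(1+|N|)$-Lipschitz. Given an integer $M\geq1$, we write $\E_N$ for the average over the integers $|N|\leq M$.

\begin{lem}\label{lem:twist}
Fix a curve $a$, an integer $K\geq1$ and a point $y\in\X$. There is $C\geq1$ such that, for all $M\geq1$ and $q\in(0,1/2]$,
\begin{align}
\E_N|D\tau_a^{KN}v|^{-q}&\leq C^q\big(|v|+M|\dd\vartheta_a(v)||X_a(x)|\big)^{-q}&&\text{for }0\neq v\in T_x\X,\label{eq:twist1}\\
\E_N\dist(\tau_a^Nx,\tau_a^Ny)^{-q}&\leq C^q\dist(x,y)^{-q}&&\text{for }x\neq y.\label{eq:twist2}
\end{align}
\end{lem}
\begin{proof}
By Jensen's inequality it suffices to treat $q=1/2$. In this proof, $c$ and $C$ denote positive constants independent of $M$, $x$ and $v$.

Let $w=\frac K2\dd\vartheta_a(v)X_a(x)$, so that $|D\tau_a^{KN}v|\geq c|v+Nw|$. If $M|w|\leq|v|/2$, then \eqref{eq:twist1} is clear. Otherwise, let $t_0\in\R$ minimize $|v+tw|$. Then $|v+Nw|\geq|N-t_0||w|$. Since $\dd\vartheta_a(w)=0$, we also have $|v+Nw|\geq c|\dd\vartheta_a(v)|\geq c|w|$. Hence
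\[
\E_N|v+Nw|^{-1/2}\leq C|w|^{-1/2}\,\E_N(1+|N-t_0|)^{-1/2}\leq C(M|w|)^{-1/2},
\]
which proves \eqref{eq:twist1}.

For \eqref{eq:twist2} we may use a $\Phi_a$-invariant Riemannian metric, since this changes distances by a bounded factor. With $\Delta=(\vartheta_a(y)-\vartheta_a(x))/2$, we then have
\[
\dist(\tau_a^Nx,\tau_a^Ny)=\dist(x,\Phi_a^{N\Delta}y).
\]
If $M|\Delta||X_a(y)|\leq\dist(x,y)/2$, this is at least $\dist(x,y)/2$ and we are done. Otherwise $M|\Delta|\geq c\dist(x,y)$, and the orbit of $y$ is an embedded circle. Let $\Phi_a^{t_0}y$ be a point of this circle closest to $x$, and let $\|t\|$ be the distance from $t$ to the group of periods of $y$. Then
\[
\dist(x,\Phi_a^ty)\geq\tfrac12\dist(\Phi_a^{t_0}y,\Phi_a^ty)\geq c\|t-t_0\|.
\]
Moreover $\dist(x,\Phi_a^ty)\geq c|\Delta|$, because $\vartheta_a$ is Lipschitz and $\Phi_a$-invariant. It follows that $\dist(x,\Phi_a^{N\Delta}y)\geq c\|t-t_0\|$ whenever $|t-N\Delta|\leq|\Delta|/2$. The left-hand side of \eqref{eq:twist2} is thus at most a constant times the mean of $\|t-t_0\|^{-1/2}$ over an interval of length $(2M+1)|\Delta|$. That mean is at most $C(1+(M|\Delta|)^{-1/2})\leq C\dist(x,y)^{-1/2}$.
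\end{proof}

\subsection{Expanding random walks}\label{sec:expanding}

\begin{dfn}
Let $q\in(0,1/2]$. A finitely supported probability measure $\mu$ on $\Gamma$ is \emph{$q$-expanding} if there is $\theta<1$ such that
\begin{equation}\label{eq:expanding}
\sum_g\mu(g)|Dg\,v|^{-q}\leq\theta|v|^{-q}\qquad\text{for all non-zero }v\in T\X.
\end{equation}
\end{dfn}

By Jensen's inequality, $\mu$ is then also $q'$-expanding for $0<q'<q$.

\begin{lem}\label{lem:mu0}
Let $\mathcal A\supset\mathcal A_0$ be a finite set of curves and let $K\geq1$. For suitable $q$ and $L\geq1$, the law $\mu_0$ of $\tau_a^{KN}$, where $a\in\mathcal A$ and $|N|\leq L$ are independent and uniform, is $q$-expanding. It is symmetric and lazy.
\end{lem}
\begin{proof}
By Lemma \ref{lem:span} and compactness, there is $c>0$ such that every unit vector $v\in T_x\X$ satisfies $|\dd\vartheta_a(v)|\geq c$ for some $a\in\mathcal A$. For this curve, $|X_a(x)|\geq c$ as well. By \eqref{eq:twist1},
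\[
\sum_g\mu_0(g)|Dg\,v|^{-q}\leq C^q\Big(1-\frac1{|\mathcal A|}+\frac{(c^2L)^{-q}}{|\mathcal A|}\Big).
\]
This is less than $1$ if we take first $q$ small and then $L$ large.
\end{proof}

For a finite $\Gamma$-invariant set $F$, possibly empty, put $\Psi_F(x)=\sum_{y\in F}\dist(x,y)^{-q}$.

\begin{lem}\label{lem:drift}
Let $\mu$ be admissible and $q$-expanding. There are $\theta<1$ and $C_\mu$ such that \eqref{eq:expanding} and the following statements hold for every finite invariant set $F$.
\begin{enumerate}
\item For all $k\geq1$ and $x\notin F$, we have $\sum_g\mu^{*k}(g)\Psi_F(gx)\leq\theta^k\Psi_F(x)+C_\mu|F|$.
\item If $\nu$ is a stationary probability measure with $\nu(F)=0$, then $\int\Psi_F\,\dd\nu\leq C_\mu|F|$.
\item If $\nu$ is an atom-free stationary probability measure, then $\nu(B)^2\leq C_\mu(2r)^q$ for every ball $B$ of radius $r$.
\item If the points $x_j$ stay at a positive distance from $F$, then every weak limit of $\mu^{*k_j}*\delta_{x_j}$ gives zero mass to $F$.
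\end{enumerate}
\end{lem}
\begin{proof}
Increase $\theta$ slightly. By Taylor's formula, $\sum_g\mu(g)\dist(gx,gy)^{-q}\leq\theta\dist(x,y)^{-q}$ when $\dist(x,y)$ is small. On the remaining pairs the left-hand side is bounded. Iterating, we obtain
\begin{equation}\label{eq:twopoint}
\sum_g\mu^{*k}(g)\dist(gx,gy)^{-q}\leq\theta^k\dist(x,y)^{-q}+C_\mu\qquad(x\neq y).
\end{equation}
Each $g$ permutes $F$, so summing over $y\in F$ gives (1). Statement (4) follows from (1), because $\Psi_F$ is lower semicontinuous and infinite on $F$.

For (2), stationarity and (1) give $\int\min(\Psi_F,T)\,\dd\nu\leq\int\min(\theta^k\Psi_F+C_\mu|F|,T)\,\dd\nu$. Let $k\to\infty$ and then $T\to\infty$.

For (3), the Cauchy-Schwarz and Markov inequalities give
\[
\nu(B)^2\leq\sum_g\mu^{*k}(g)\nu(g^{-1}B)^2\leq\iint\min\Big(1,(2r)^q\big(\theta^k\dist(x,y)^{-q}+C_\mu\big)\Big)\,\dd\nu(x)\,\dd\nu(y).
\]
The diagonal has measure zero, and we let $k\to\infty$.
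\end{proof}

\subsection{Moments of measures}

For each $r>0$, fix a finite Borel partition $\PP_r$ of $\X$ into cells of diameter at most $r$. We require that, for $L\geq1$, a set of diameter at most $Lr$ meets at most $C_0L^d$ cells, where $C_0$ depends only on $\X$. The Voronoi cells of a maximal $r/2$-separated set will do. The cell containing $x$ is denoted by $\PP_r(x)$.

For $\eta\in(0,1/2]$ and a finite measure $\lambda$, let
\[
S(\lambda,r)=\sum_{Q\in\PP_r}\lambda(Q)^{1+\eta}.
\]
This is convex and increasing in $\lambda$. There is $C_1$, depending only on $\X$, such that
\begin{equation}\label{eq:balls}
\int\lambda(B(x,2r))^\eta\,\dd\lambda(x)\leq C_1S(\lambda,r).
\end{equation}
Indeed, the integral is at most the sum of $\lambda(Q)\lambda(Q')^\eta\leq\lambda(Q)^{1+\eta}+\lambda(Q')^{1+\eta}$ over the pairs of cells at distance at most $2r$.

Next, let $g\in\Gamma$ and let $w\geq0$ be a bounded Borel function. Suppose that $g^{-1}Q'$ meets at most $L$ cells of $\PP_R$ for each $Q'\in\PP_r$. Then
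\begin{equation}\label{eq:holder}
S(g_*(w\lambda),r)\leq L^\eta\sum_{Q\in\PP_R}\int_Qw(x)^{1+\eta}\,\lambda\big(Q\cap g^{-1}\PP_r(gx)\big)^\eta\,\dd\lambda(x).
\end{equation}
This follows from H\"older's inequality, applied first to the sum over the at most $L$ pieces $Q\cap g^{-1}Q'$ of $g^{-1}Q'$, and then to the integral over each piece.

\section{The skeleton of the proof}\label{sec:skeleton}

\subsection{Three technical lemmata}

We identify functions with distributions by means of $\nuG$, and we write $H^s$ for the Sobolev spaces of $\X$. The first lemma says that an expanding walk equidistributes anything that is almost square integrable.

\begin{lem}[Smoothing Lemma]\label{lem:smoothing}
Let $\mu$ be lazy and $q$-expanding. Assume that the group generated by its support contains a non-trivial power of $\tau_a$ for every $a\in\mathcal A_0$. There are $C$ and $\rho<1$ such that
\[
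\|\mu^{*k}*u-\langle u,1\rangle\|_{H^{-q/2}}\leq C\rho^k\|u\|_{H^{-q/2}}\qquad\text{for all }u\in H^{-q/2}\text{ and }k\geq0.
\]
\end{lem}

The second lemma provides many twists in general position at a typical point of the walk.

\begin{lem}[Genericity Lemma]\label{lem:generic}
Let $\mu_0$ be symmetric, admissible and $q$-expanding. Let $m\geq d$ and $\varepsilon>0$. There are curves $a_1,\ldots,a_m$, a closed set $Y\subset\X$ and a finite invariant set $F$ with the following properties.
\begin{enumerate}
\item If $x\notin Y$, then any $d$ of the vectors $X_{a_i}(x)$ are linearly independent.
\item If $\K\subset\X\smallsetminus F$ is compact and $k$ is large enough, then
\[
\mu_0^{*k}\{h:\dist(hx,Y)<1/k\}\leq2\varepsilon\qquad\text{for all }x\in\K.
\]
\end{enumerate}
\end{lem}

The third lemma is a statement in Euclidean space, modelled on \eqref{eq:derivative}. Let $m\geq d\geq2$ and $\Lambda\geq1$. Consider vectors $u_1,\ldots,u_m\in\R^d$ and linear forms $\ell_1,\ldots,\ell_m$ with $\ell_i(u_i)=0$. We call this family \emph{$\Lambda$-generic} if all its members have norm at most $\Lambda$, and if any $d$ of the $u_i$, and any $d$ of the $\ell_i$, have a determinant of absolute value at least $1/\Lambda$. For $r>0$ and $\beta\in(0,1)$, put
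\[
E_{i,N}=\{v\in\R^d:|v+N\ell_i(v)u_i|\leq\Lambda r\},\qquad J=\lceil4d/\beta\rceil,\qquad\sigma=\beta/(2d).
\]

\begin{lem}[Key Lemma]\label{lem:key}
There are $C$ and $M_0$, depending only on $(d,\beta,m,\Lambda)$, with the following property. Take a $\Lambda$-generic family, $M\geq M_0$, $r>0$, $t\in[\beta,d-\beta]$, and a finite measure $\lambda$ on $\R^d$. Then, for every $x$ outside a set of $\lambda$-measure at most $C\lambda(\R^d)/\log M$, the inequality
\[
\E_N\,\lambda(x+E_{i,N})\leq M^{-\sigma}\max_{j\in\Z,\,|j|\leq J}M^{-tj/J}\lambda\big(B(x,rM^{j/J})\big)
\]
holds for all but at most $d(J+1)$ indices $i$.
\end{lem}

In words, if $\lambda$ has dimension at least $t$ between the scales $r/M$ and $rM$, then its image under a typical twist does strictly better at scale $r$. It matters that $J$ and $\sigma$ do not depend on $m$ or $\Lambda$.

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
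Choose $K$ with $\tau_a^K\in H$ for all $a\in\mathcal A_0$. Let $\mu_0$ be given by Lemma \ref{lem:mu0} for $\mathcal A=\mathcal A_0$. The operator $Tf=\mu_0*f$ is self-adjoint on $L^2$. If $f$ is smooth and has zero mean, then the Smoothing Lemma gives
\[
|\langle T^kf,f\rangle|\leq C\rho^k\|f\|_{H^{-q/2}}\|f\|_{H^{q/2}}.
\]
So the spectral measure of $f$ is supported in $[-\rho,\rho]$. By density, $\|Tf\|_2\leq\rho\|f\|_2$ for every $f\in L^2$ of zero mean. The theorem follows with $S=\supp\mu_0$ and $\varepsilon=1-\rho$.
\end{proof}

\begin{cor}\label{cor:mixing}
Let $\mu$ be any lazy probability measure whose support generates a group $H$ as in Theorem \ref{thm:gap}. There is $\rho<1$ such that $\|\mu^{*k}*f\|_2\leq\rho^k\|f\|_2$ for every $f\in L^2$ of zero mean.
\end{cor}
\begin{proof}
For a unit vector $f$ of zero mean,
\[
1-\|\mu*f\|_2^2=\frac12\sum_{g,h}\mu(g)\mu(h)\|g_*f-h_*f\|_2^2\geq\frac{\mu(1)}2\sum_g\mu(g)\|g_*f-f\|_2^2 .
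\]
Each element of the finite set $S$ is a word in $\supp\mu$. By Theorem \ref{thm:gap}, the last sum is therefore bounded below independently of $f$.
\end{proof}

\subsection{The measure $\mu_*$}\label{sec:choices}

Fix $\mu_1$ and $p$ as in Theorem \ref{thm:stationary}. The group $\Gamma$ is generated by finitely many Dehn twists \cite{FM12}. So Lemma \ref{lem:mu0}, with $K=1$, provides a symmetric admissible measure $\mu_0$ which is $q$-expanding for all small $q$. We make the following choices, in this order.

\begin{enumerate}
\item Let $\Lambda_1\geq1$ be a Lipschitz constant for all $g^{\pm1}$ with $g\in\supp\mu_1$. Choose $q$ such that $\mu_0$ is $q$-expanding and $\Lambda_1^q\leq1+p/10$. Let $\theta$ and $C_{\mu_0}$ be given by Lemma \ref{lem:drift}.
\item Put $\beta=q/4$, and let $J$ and $\sigma$ be as in the Key Lemma. Choose $\kappa>0$ and then $\varepsilon\in(0,1/4)$ such that
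\begin{equation}\label{eq:kappa}
4C_1(2J+1)e^{-\sigma\kappa}\leq\tfrac18,\qquad12\,\varepsilon^{1/4}e^{d\kappa}\leq\tfrac18.
\end{equation}
\item Choose $m\geq d(J+1)/\varepsilon$. Let $a_1,\ldots,a_m$, $Y$ and $F$ be given by the Genericity Lemma.
\item By Lemma \ref{lem:twist}, and because $\Gamma$ permutes $F$, there is $C_2$ such that
\[
\E_N|D\tau_{a_i}^Nv|^{-q}\leq C_2|v|^{-q},\qquad\E_N\Psi_F(\tau_{a_i}^Nx)\leq C_2\Psi_F(x)
\]
for all $i$ and \emph{all} $M$. Choose $\delta>0$ with $\delta(C_2+1)C_{\mu_0}|F|\leq1$. Put
\[
V=1+\delta\Psi_F,\qquad\K=\{V\leq1/\varepsilon\}.
\]
The set $\K$ is compact and disjoint from $F$.
\item Choose $k$ such that $C_2\theta^k\leq\varepsilon$ and Lemma \ref{lem:generic}(2) holds for $\K$.
\item Let $M$ be an integer that is large with respect to all previous choices. Put $\eta=\kappa/\log M$, so that $M^\eta=e^\kappa$ and $\eta\leq1/2$.
\end{enumerate}

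\begin{dfn}
The measure $\mu_*$ is the law of $g=h'\tau_{a_i}^Nh$. Here $h$ and $h'$ have law $\mu_0^{*k}$, the index $i$ is uniform in $\{1,\ldots,m\}$, the integer $N$ is uniform in $[-M,M]$, and the four variables are independent. We write $\E$ for the corresponding expectation.
\end{dfn}

The measure $\mu_*$ is symmetric and admissible, so $\mu=(1-p)\mu_1+p\mu_*$ is admissible. For a unit vector $v$ we have $\E|Dg\,v|^{-q}\leq C_2\theta^{2k}\leq1/4$. Since
\begin{equation}\label{eq:p}
(1-p)(1+p/10)+p/4\leq1-p/2,
\end{equation}
the measure $\mu$ is $q$-expanding. Lemma \ref{lem:drift}(1) for $\mu_0$ gives
\[
\E\,\Psi_F(gx)\leq C_2\theta^k\Psi_F(x)+(C_2+1)C_{\mu_0}|F|,
\]
and therefore
\begin{equation}\label{eq:V}
\E\,V(gx)\leq2+\varepsilon V(x).
\end{equation}

\subsection{Raising the dimension}

Let $\nu$ be an atom-free $\mu$-stationary probability measure. We have no general position statement near $F$, and we make up for this with a weight. Put
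\[
\lambda=V^{1/4}\nu,\qquad Z_t(r)=r^{-t\eta}S(\lambda,r).
\]
Lemma \ref{lem:drift}(2), applied to $\mu$, gives $\int V\,\dd\nu<\infty$. In particular $\lambda$ is finite.

\begin{prop}\label{prop:increment}
If $M$ is large enough, then there is $r_*\in(0,1)$ such that, for all $r\leq r_*$ and $t\in[\beta,d-\beta]$,
\[
Z_t(r)\leq(1-p/2)Z^*,\qquad\text{where }Z^*=\max_{|j|\leq J}Z_t(rM^{j/J}).
\]
\end{prop}
\begin{proof}
Let $w_g=(V\circ g/V)^{1/4}$. Stationarity gives $\lambda=\sum_g\mu(g)g_*(w_g\lambda)$. By convexity,
\begin{equation}\label{eq:convex}
S(\lambda,r)\leq\sum_g\mu(g)\,S(g_*(w_g\lambda),r).
\end{equation}
If $g\in\supp\mu_1$, then $w_g\leq\Lambda_1^{q/4}$. For large $M$, inequality \eqref{eq:holder} with $R=r$ gives
\begin{equation}\label{eq:mu1}
S(g_*(w_g\lambda),r)\leq(C_0\Lambda_1^d)^\eta\Lambda_1^{q/2}S(\lambda,r)\leq(1+p/10)S(\lambda,r).
\end{equation}

Now let $g=h'\tau_{a_i}^Nh$. The map $g^{-1}$ is $O(M)$-Lipschitz. So \eqref{eq:holder} applies with $R=Mr$ and with $L$ independent of $M$, and $L^\eta\leq2$ for large $M$. For $x\in Q\in\PP_{Mr}$, put
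\[
G_g(x)=\lambda\{y\in Q:\dist(gx,gy)\leq r\}\leq\lambda(Q).
\]
By the Cauchy-Schwarz and Jensen inequalities,
\begin{equation}\label{eq:CS}
\E\,S(g_*(w_g\lambda),r)\leq2\sum_{Q\in\PP_{Mr}}I_Q,\qquad I_Q=\int_Q\big(\E\,w_g^4\big)^{\frac{1+\eta}4}\big(\E\,G_g^{2\eta}\big)^{\frac12}\,\dd\lambda.
\end{equation}
By \eqref{eq:V}, we have $\E\,w_g^4\leq3$ everywhere and $\E\,w_g^4\leq3\varepsilon$ outside $\K$. The first factor in $I_Q$ is thus at most $2$ everywhere, and at most $2\varepsilon^{1/4}$ outside $\K$. Set
\[
\MM(x)=\max_{|j|\leq J}M^{-tj/J}\lambda\big(B(x,2rM^{j/J})\big).
\]
We claim that
\begin{equation}\label{eq:IQ}
I_Q\leq2e^{-\sigma\kappa}\int_Q\MM^\eta\,\dd\lambda+6\,\varepsilon^{1/4}\lambda(Q)^{1+\eta}.
\end{equation}

This is clear if $Q$ does not meet $\K$. Otherwise, pick $x_Q\in Q\cap\K$. We identify $Q$ with a subset of $\R^d$ by normal coordinates at $x_Q$, which distort distances by a factor at most $2$ when $r$ is small. Call $h\in\supp\mu_0^{*k}$ \emph{good} if $\dist(hx_Q,Y)\geq1/k$. The probability that $h$ is not good is at most $2\varepsilon$. For a good $h$, put
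\[
u_i=X_{h^{-1}a_i}(x_Q),\qquad\ell_i=\tfrac12(\dd\vartheta_{h^{-1}a_i})_{x_Q}.
\]
The $u_i$ are the images of the vectors $X_{a_i}(hx_Q)$ under $Dh^{-1}$, and $\ell_i=\pm\frac12\omG(u_i,\cdot)$. There are finitely many $h$, and the set $\{\dist(\cdot,Y)\geq1/k\}$ is compact. So this family is $\Lambda$-generic, for some $\Lambda$ independent of $M$, $r$, $Q$ and $h$.

Write $g=h'h\tau$ with $\tau=\tau^N_{h^{-1}a_i}$. Let $x,y\in Q$ satisfy $\dist(gx,gy)\leq r$. Then $\dist(\tau x,\tau y)\leq Cr$, with $C$ independent of $M$. In normal coordinates at $x_Q$ and at $\tau x_Q$,
\[
\tau y-\tau x=D_{x_Q}\tau\,(y-x)+O_M(r^2).
\]
The error is at most $r$ if $r\leq r_*(M)$. By \eqref{eq:derivative}, after enlarging $\Lambda$ independently of $M$, we get $y-x\in E_{i,N}$. Thus $G_g(x)\leq\lambda|_Q(x+E_{i,N})$.

Apply the Key Lemma to $\lambda|_Q$, once for each good $h$. For large $M$, the union $Q^\circ$ of the exceptional sets satisfies $\lambda(Q^\circ)\leq\varepsilon\lambda(Q)$. Let $x\in Q\smallsetminus Q^\circ$. With probability at least $1-3\varepsilon$, the pair $(h,i)$ is such that $\E_NG_g(x)\leq M^{-\sigma}\MM(x)$ for every $h'$. Since $2\eta\leq1$, Jensen's inequality gives
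\[
\big(\E\,G_g(x)^{2\eta}\big)^{1/2}\leq\big((M^{-\sigma}\MM(x))^{2\eta}+3\varepsilon\lambda(Q)^{2\eta}\big)^{1/2}\leq e^{-\sigma\kappa}\MM(x)^\eta+2\varepsilon^{1/2}\lambda(Q)^\eta.
\]
On $Q^\circ$ we use the bound $G_g\leq\lambda(Q)$. As $4\varepsilon^{1/2}+2\varepsilon\leq6\varepsilon^{1/4}$, this proves \eqref{eq:IQ}.

By \eqref{eq:balls}, we have $r^{-t\eta}\int\MM^\eta\,\dd\lambda\leq C_1(2J+1)Z^*$. Moreover $r^{-t\eta}S(\lambda,Mr)=e^{t\kappa}Z_t(Mr)\leq e^{d\kappa}Z^*$. Hence \eqref{eq:CS}, \eqref{eq:IQ} and \eqref{eq:kappa} give
\[
r^{-t\eta}\,\E\,S(g_*(w_g\lambda),r)\leq\big(4C_1(2J+1)e^{-\sigma\kappa}+12\varepsilon^{1/4}e^{d\kappa}\big)Z^*\leq Z^*/4.
\]
Together with \eqref{eq:convex}, \eqref{eq:mu1} and \eqref{eq:p}, this proves the proposition.
\end{proof}

None of the lower bounds imposed on $M$ depends on $\nu$. We now fix $M$, and with it $\mu_*$.

\begin{cor}\label{cor:dimension}
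The function $Z_{d-\beta}$ is bounded on $(0,1]$.
\end{cor}
\begin{proof}
H\"older's inequality and Lemma \ref{lem:drift}(3) give $\lambda(Q)\leq C\nu(Q)^{3/4}\leq C'r^{3q/8}$ for $Q\in\PP_r$. Since $\beta=q/4$, the function $Z_\beta$ is bounded.

Choose $\gamma>0$ with $(1-p/2)e^{\gamma\kappa}<1$. It suffices to show that if $Z_{t'}$ is bounded and $\beta\leq t'\leq t\leq\min(t'+\gamma,d-\beta)$, then $Z_t$ is bounded. The assumption gives $Z_t(r)\leq Cr^{-\gamma\eta}$ on $(0,1]$.

Start from $r_0\leq r_*$. As long as $r_j\leq r_*$, Proposition \ref{prop:increment} provides $r_{j+1}\geq r_j/M$ with $Z_t(r_j)\leq(1-p/2)Z_t(r_{j+1})$. If some $r_j$ exceeds $r_*$, then
\[
Z_t(r_0)\leq Z_t(r_j)\leq r_*^{-t\eta}\lambda(\X)^{1+\eta}.
\]
Otherwise $Z_t(r_0)\leq C(1-p/2)^je^{j\gamma\kappa}r_0^{-\gamma\eta}$ for all $j$, and the right-hand side tends to zero. In both cases the bound is independent of $r_0$.
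\end{proof}

\subsection{Stationary measures and equidistribution}

\begin{proof}[Proof of Theorem \ref{thm:stationary}]
For (1), it suffices to show that an atom-free stationary probability measure $\nu$ equals $\nuG$. Since $\nu\leq\lambda$, Corollary \ref{cor:dimension} gives $S(\nu,r)\leq Cr^{(d-\beta)\eta}$. By Markov's inequality,
\[
\nu\{x:\nu(\PP_r(x))>r^{d-2\beta}\}\leq Cr^{\beta\eta}.
\]
Let $\Omega_j$ be the set of points $x$ such that $\nu(\PP_r(x))\leq r^{d-2\beta}$ for all $r=2^{-i}$ with $i\geq j$. Then $\nu(\Omega_j)\to1$.

The restriction $\nu_j=\nu|_{\Omega_j}$ satisfies $\nu_j(B(x,r))\leq C_jr^{d-q/2}$ for all $x$ and $r$. Consequently
\[
\iint\dist(x,y)^{q-d}\,\dd\nu_j(x)\,\dd\nu_j(y)<\infty.
\]
If $\Delta$ is the non-negative Laplacian, the kernel of $(1+\Delta)^{-q/2}$ is $O(\dist(x,y)^{q-d})$. So $\nu_j\in H^{-q/2}$. By the Smoothing Lemma,
\[
\nu=\mu^{*l}*\nu\geq\mu^{*l}*\nu_j\xrightarrow[l\to\infty]{}\nu(\Omega_j)\,\nuG
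\]
in the sense of distributions. Letting $j\to\infty$ gives $\nu\geq\nuG$, hence $\nu=\nuG$.

For (2), let the points $x_j$ lie in a compact set that meets no finite orbit, and let $k_j\to\infty$. Any weak limit of $\mu^{*k_j}*\delta_{x_j}$ is stationary. By Lemma \ref{lem:drift}(4), it gives zero mass to each finite orbit. By (1), it equals $\nuG$. This is the uniform convergence claimed.
\end{proof}

\section{Proof of the Smoothing Lemma}\label{sec:smoothing}

Let $s=q/2$, and write $\|\cdot\|_{-s}$ for the norm of $H^{-s}$. Let $U_gu=u\circ g^{-1}$ and $T=\sum_g\mu(g)U_g$, so that $Tu=\mu*u$. The argument is that of DeWitt-Dolgopyat \cite{DD25}, which is short in our setting. We refer to \cite{Shu01} for the pseudodifferential calculus.

\subsection{High frequencies}

The operator $A=(1+\Delta)^{-s}$ is pseudodifferential with principal symbol $|\xi|^{-q}$, and $\|u\|_{-s}^2=\langle Au,u\rangle$. The operator $U_g^*AU_g=U_g^{-1}AU_g$ has principal symbol $|\xi\circ(Dg)^{-1}|^{-q}$. Since $g$ is symplectic, this equals $|Dg\,v|^{-q}$ when $\xi=\omG(v,\cdot)$.

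By \eqref{eq:expanding}, there is thus $\theta'<1$ such that $\theta'A-\sum_g\mu(g)U_g^*AU_g$ has a positive principal symbol. Convexity and G\aa rding's inequality give
\[
\|Tu\|_{-s}^2\leq\sum_g\mu(g)\|U_gu\|_{-s}^2\leq\theta'\|u\|_{-s}^2+C\|u\|_{-s-1/2}^2 .
\]
So $T$ has norm less than $1$ on the closed span of the eigenfunctions of $\Delta$ with large enough eigenvalue. This subspace has finite codimension. On $H^{-s}$, the operator $T$ is therefore the sum of an operator of finite rank and one of norm less than $1$.

It follows that the spectrum of $T$ in $\{|z|\geq1\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. Let $\Pi$ be the associated spectral projection and let $E$ be its range. Then $\|T^k(1-\Pi)\|\leq C\rho^k$ for some $\rho<1$. It remains to show that $E$ consists of the constants. Indeed, $T$ preserves $\langle u,1\rangle$, so this forces $\Pi u=\langle u,1\rangle$.

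\subsection{The peripheral spectrum}

The space $L^2$ is dense in $H^{-s}$ and $E$ is finite-dimensional, so $E=\Pi(L^2)$. For $u\in L^2$, the sequence $T^ku$ is bounded in $L^2$. Hence the powers of $T|_E$ are bounded, and $T|_E$ is diagonalizable with eigenvalues of modulus one. Choose $k_j\to\infty$ such that $T^{k_j}|_E$ tends to the identity. For $u\in L^2$, the vector $\Pi u=\lim T^{k_j}u$ is the limit in $H^{-s}$ of a bounded sequence in $L^2$. Therefore $E\subset L^2$.

Let $u\in L^2$ be non-zero with $Tu=zu$ and $|z|=1$. Strict convexity of $L^2$ gives $U_gu=zu$ for all $g\in\supp\mu$. As $\mu$ is lazy, $z=1$. So $u$ is invariant under a non-trivial power $\tau_a^K$, for each $a\in\mathcal A_0$.

We conclude as in \cite{GX11,Mar22}. Expand $u=\sum_ju_j$ in Fourier series for the circle action $\Phi_a$, with $u_j\circ\Phi_a^t=e^{2\mathrm ijt}u_j$. Invariance under $\tau_a^K$ means that $e^{\mathrm ijK\vartheta_a}u_j=u_j$ for all $j$. If the analytic function $\vartheta_a$ is not constant, then its level sets have measure zero, and $u_j=0$ for $j\neq0$. If it is constant, then $X_a=0$. In either case $X_au=0$ as a distribution. By Lemma \ref{lem:span}, these vector fields span every tangent space. Since $\X$ is connected, $u$ is constant. \qed

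\section{Proof of the Genericity Lemma}\label{sec:generic}

\subsection{Curves in general position}

Let $\mathcal B$ be the set of the $d$ curves $b_i$ and $b_i'$. By Theorem \ref{thm:known}(3), the brackets $\{\vartheta_{b_i},\vartheta_{b_i'}\}$ are not identically zero. The same holds for $\{\vartheta_{b_i'},\vartheta_{b_{i+1}'}\}$, because a cyclic relabelling of $c_1,\ldots,c_n$ turns $(b_i',b_{i+1}')$ into $(b_1,b_1')$. By analyticity, there is a non-empty open set on which none of these brackets vanishes.

For $i\neq j$, the curve $b_i$ is disjoint from $b_j$ and from $b_j'$. On our open set, the matrix of Poisson brackets of $\mathcal B$ thus has the block form $\left(\begin{smallmatrix}0&D\\-D&*\end{smallmatrix}\right)$, with $D$ diagonal and invertible. So the functions $\vartheta_b$, $b\in\mathcal B$, are local coordinates there. We can therefore pick a point $x_0$ of this set with $\vartheta_b(x_0)\in\pi\Q$ for all $b\in\mathcal B$.

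Choose $K\geq1$ with $K\vartheta_b(x_0)\in2\pi\Z$ for all $b\in\mathcal B$. Each $\tau_b^K$ fixes $x_0$. By \eqref{eq:derivative}, its derivative at $x_0$ is the transvection
\[
v\longmapsto v+\tfrac K2\,\dd\vartheta_b(v)X_b(x_0).
\]
Let $G\subset\mathrm{GL}(T_{x_0}\X)$ be the group generated by these transvections.

The group $G$ acts irreducibly. Indeed, a non-zero invariant subspace contains a vector $v$ with $\dd\vartheta_b(v)\neq0$ for some $b\in\mathcal B$, so it contains $X_b(x_0)$. It then contains $X_{b'}(x_0)$ for every $b'\in\mathcal B$ with $\{\vartheta_b,\vartheta_{b'}\}(x_0)\neq0$. The non-zero brackets listed above connect all of $\mathcal B$, so the subspace is all of $T_{x_0}\X$.

As $G$ is generated by unipotent elements, its Zariski closure is connected, hence an irreducible variety. For each non-zero linear form $\ell$, the regular function $A\mapsto\ell(AX_{b_1}(x_0))$ is not identically zero on $G$. Neither is a finite product of such functions. So the $G$-orbit of $X_{b_1}(x_0)$ lies in no finite union of hyperplanes. This orbit consists of vectors $X_{gb_1}(x_0)$ with $g\in\Gamma$. We can thus choose curves $a_1,\ldots,a_m$, one at a time, so that any $d$ of the vectors $X_{a_i}(x_0)$ are independent.

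Let $Y$ be the set of points where some $d$ of the vectors $X_{a_i}$ are dependent. It is the zero set of a non-zero analytic function, namely a product of determinants. This proves (1).

\subsection{Avoiding the set $Y$}

In this subsection, stationary means $\mu_0$-stationary.

\begin{lem}\label{lem:finite}
Any weak limit of uniform measures on pairwise distinct finite orbits is invariant and atom-free. In particular, there are at most countably many finite orbits.
\end{lem}
\begin{proof}
The limit is invariant, so its atoms lie on finite orbits. Let $O$ be a finite orbit. By Lemma \ref{lem:drift}(2), the integral of $\Psi_O$ against the uniform measure on any other finite orbit is at most $C_{\mu_0}|O|$. So the limit gives zero mass to $O$.

A limit of uniform measures on sets of bounded cardinality has atoms. Hence there are only finitely many orbits of each finite cardinality.
\end{proof}

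\begin{lem}\label{lem:analytic}
If $\nu$ is an atom-free stationary probability measure, then $\nu(Y)=0$.
\end{lem}
\begin{proof}
Call a set \emph{analytic} if it is the common zero set of a family of analytic functions on $\X$. The ring of analytic functions on a compact real-analytic manifold is Noetherian \cite{Fri67}, so decreasing sequences of analytic sets stabilize. Call an analytic set \emph{minimal} if it has positive measure and its proper analytic subsets have measure zero.

Suppose that $\nu(Y)>0$. Then minimal sets exist, and $\X$ is not one of them. Two distinct minimal sets meet in a null set. The measures of minimal sets therefore have a maximum, which is attained by finitely many of them.

Since $\mu_0$ is symmetric and its support generates $\Gamma$, the group $\Gamma$ preserves the null sets of $\nu$. It thus permutes the minimal sets. The identity $\nu(Z)=\sum_g\mu_0(g)\nu(g^{-1}Z)$ shows that it permutes those of maximal measure. Their union is closed, invariant, and has empty interior. By Theorem \ref{thm:known}(4), it consists of finite orbits. By Lemma \ref{lem:finite}, it is countable. But it has positive measure and $\nu$ is atom-free, a contradiction.
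\end{proof}

Let $F$ be the union of the finite orbits $O$ with $|O\cap Y|>\varepsilon|O|$. This set is finite. Otherwise, Lemma \ref{lem:finite} would produce an atom-free invariant measure giving mass at least $\varepsilon$ to the closed set $Y$, which contradicts Lemma \ref{lem:analytic}. By that lemma and the decomposition of stationary measures, every stationary probability measure $\nu$ with $\nu(F)=0$ satisfies $\nu(Y)\leq\varepsilon$.

Suppose that (2) fails for a compact set $\K\subset\X\smallsetminus F$. There are then $k_j\to\infty$ and $x_j\in\K$ such that $\mu_0^{*k_j}*\delta_{x_j}$ gives mass more than $2\varepsilon$ to the $1/k_j$-neighbourhood of $Y$. A weak limit $\nu$ of these measures is stationary and satisfies $\nu(Y)\geq2\varepsilon$. It also satisfies $\nu(F)=0$, by Lemma \ref{lem:drift}(4). This contradiction proves (2). \qed

\section{Proof of the Key Lemma}\label{sec:key}

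By scaling we may take $r=1$. In this section, $C$ denotes constants that depend only on $(d,\beta,m,\Lambda)$, and $B_\rho$ is the closed ball of radius $\rho$ about the origin. A \emph{body} is a compact convex symmetric neighbourhood of the origin.

For a set $A$, we write $[A]$ for the function $x\mapsto\lambda(x+A)$ on the support of $\lambda$. It is positive when $A$ is a body. We write $f\preccurlyeq f'$ if $f\leq(\log M)^Cf'$ outside a set of measure at most $C\lambda(\R^d)/\log M$. Boundedly many such relations can be chained and multiplied, and positive factors can be cancelled.

\subsection{Two inequalities for convex bodies}

The second statement below is a pointwise form of the submodularity of entropy.

\begin{lem}\label{lem:bodies}
Let $A$ and $A'$ be bodies.
\begin{enumerate}
\item If $A'\subset CA$, then $[A']\preccurlyeq[A]$.
\item We have $[A]\,[A']\preccurlyeq[A\cap A']\,[A+A']$.
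\end{enumerate}
\end{lem}
\begin{proof}
We use the following remark: if $A''$ is a body and $\Omega\subset x+A''$ for all $x\in\Omega$, then $\int_\Omega[A'']^{-1}\,\dd\lambda\leq1$.

Any translate of $CA$ is covered by $(4C+1)^d$ translates of $A/2$. By Fubini's theorem and the remark,
\[
\int\frac{[CA]}{[A]}\,\dd\lambda=\int\Big(\int_{y+CA}\frac{\dd\lambda}{[A]}\Big)\dd\lambda(y)\leq(4C+1)^d\lambda(\R^d).
\]
Markov's inequality gives (1).

In view of (1) and Markov's inequality, (2) follows from
\begin{equation}\label{eq:submodular}
\int\frac{[A]\,[A']}{[2(A\cap A')]\,[2(A+A')]}\,\dd\lambda\leq\lambda(\R^d).
\end{equation}
Write the left-hand side as an integral over the triples $(x,y,z)$ with $y\in x+A$ and $z\in x+A'$. For such a triple,
\[
z\in y+A+A'\subset x+2(A+A').
\]
For fixed $y$ and $z$, the point $x$ ranges over $\Omega=(y+A)\cap(z+A')$, and $\Omega\subset x+2(A\cap A')$ for all $x\in\Omega$. By the remark, the integral in $x$ is at most $1/\lambda(y+A+A')$. Integrating over $z\in y+A+A'$ and then over $y$ gives \eqref{eq:submodular}.
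\end{proof}

\subsection{Averaging over the twist parameter}

Let $\mathcal S=\{0,1/J,\ldots,1\}$. For $s\in\mathcal S$, consider the body
\[
R_{i,s}=\big\{v\in B_1+[-M^{1-s},M^{1-s}]u_i\ :\ |\ell_i(v)|\leq M^{-s}\big\}.
\]

\begin{lem}\label{lem:kaufman}
For every $i$, we have $\E_N[E_{i,N}]\leq CM^{1/J}\sum_{s\in\mathcal S}M^{s-1}[\Lambda^2R_{i,s}]$.
\end{lem}
\begin{proof}
Suppose that $v\in E_{i,N}$ for some $|N|\leq M$. Then $v=w-N\ell_i(v)u_i$ with $|w|\leq\Lambda$. Since $\ell_i(u_i)=0$, we have $|\ell_i(v)|=|\ell_i(w)|\leq\Lambda^2$. Let $s$ be the largest element of $\mathcal S$ with $|\ell_i(v)|\leq\Lambda^2M^{-s}$. Then $v\in\Lambda^2R_{i,s}$.

If $s<1$, then $|\ell_i(v)|>M^{-s-1/J}$. Genericity bounds $|u_i|$ from below, so the integers $N$ with $v\in E_{i,N}$ lie in an interval of length at most $CM^{s+1/J}$. The proportion of such $N$ is thus at most $CM^{s-1+1/J}$. This bound is trivially true if $s=1$. Integrating with respect to $\lambda$ proves the lemma.
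\end{proof}

\subsection{Averaging over the curves}

\begin{lem}\label{lem:LW}
For every $s\in\mathcal S$ and every set $I$ of $d$ indices,
\[
\prod_{i\in I}[\Lambda^2R_{i,s}]\preccurlyeq[B_{M^{1-s}}]\,[B_1]^{d-2}\,[B_{M^{-s}}].
\]
\end{lem}
\begin{proof}
For a non-empty subset $I'\subset I$, define
\[
T_{I'}=B_1+\sum_{i\in I'}[-M^{1-s},M^{1-s}]u_i,\qquad L_{I'}=\{v\in B_1:|\ell_i(v)|\leq M^{-s}\text{ for all }i\in I'\}.
\]
We write $T_i$ and $L_i$ when $I'=\{i\}$. Let $i\in I\smallsetminus I'$.

The vectors $u_j$, $j\in I$, are uniformly independent, so $T_{I'}\cap T_i\subset CB_1$. Also $T_{I'}+T_i\subset2T_{I'\cup\{i\}}$. Lemma \ref{lem:bodies} gives $[T_{I'}][T_i]\preccurlyeq[B_1][T_{I'\cup\{i\}}]$. Since $T_I\subset CB_{M^{1-s}}$, induction yields
\begin{equation}\label{eq:tubes}
\prod_{i\in I}[T_i]\preccurlyeq[B_1]^{d-1}[B_{M^{1-s}}].
\end{equation}

Similarly, $L_{I'}\cap L_i=L_{I'\cup\{i\}}$ and $L_{I'}+L_i\subset2B_1$. The forms $\ell_j$, $j\in I$, are uniformly independent, so $L_I\subset CB_{M^{-s}}$. Hence
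\begin{equation}\label{eq:slabs}
\prod_{i\in I}[L_i]\preccurlyeq[B_1]^{d-1}[B_{M^{-s}}].
\end{equation}

Finally, $R_{i,s}\cap B_1=L_i$ and $R_{i,s}+B_1\subset2T_i$. Lemma \ref{lem:bodies} gives $[\Lambda^2R_{i,s}][B_1]\preccurlyeq[L_i][T_i]$. Multiply these relations over $i\in I$, use \eqref{eq:tubes} and \eqref{eq:slabs}, and divide by $[B_1]^d$.
\end{proof}

\subsection{End of the proof}

Let $\MM=\max_{|j|\leq J}M^{-tj/J}[B_{M^{j/J}}]$. The right-hand side in Lemma \ref{lem:LW} is at most $\MM^dM^{t(1-2s)}$. Discard the exceptional sets of that lemma for all pairs $(s,I)$. Their union has measure at most $C\lambda(\R^d)/\log M$.

At any remaining point, and for each $s\in\mathcal S$, fewer than $d$ indices $i$ can violate the inequality
\[
[\Lambda^2R_{i,s}]\leq(\log M)^C\,M^{(1-2s)t/d}\,\MM ,
\]
since $d$ such indices would contradict Lemma \ref{lem:LW}. So all but at most $d(J+1)$ indices satisfy it for every $s$. For these indices, Lemma \ref{lem:kaufman} gives
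\[
\E_N[E_{i,N}]\leq C(\log M)^CM^{1/J}\,\MM\,\max_{s\in[0,1]}M^{s-1+(1-2s)t/d}.
\]
The last exponent is affine in $s$. It equals $t/d-1$ at $s=0$ and $-t/d$ at $s=1$, and both values are at most $-\beta/d$. Since $1/J\leq\beta/(4d)$, the right-hand side is at most $M^{-\beta/(2d)}\MM$ for large $M$. This proves the Key Lemma. \qed

\end{document}
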